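\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Weakly PIC1 manifolds with non-collapsed unit balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal cover of a complete noncompact PIC1 manifold of dimension $n\geq5$ is diffeomorphic to $\R^n$, provided that the volume of unit balls is bounded from below. Neither volume growth nor a curvature bound is assumed. More generally, the universal cover of a non-collapsed weakly PIC1 manifold is the Riemannian product of a compact manifold and a manifold homeomorphic to a Euclidean space. The main ingredient is a minimum principle for the volume of the compact factors which split off at infinity.
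\end{abstract}

\maketitle

\section{Introduction}

Isotropic curvature first appeared in the work of Micallef and Moore \cite{MM} on minimal two-spheres, together with the following condition.

\begin{defn}\label{pic1}
A Riemannian manifold $M$ of dimension $n\geq4$ is weakly PIC1 if
$$R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\geq0$$
for every orthonormal four-frame and every $\lambda\in[0,1]$. It is PIC1 if the inequality is always strict. We call $M$ non-collapsed if $\inf_{x\in M}\vol B(x,1)>0$.
\end{defn}

In dimensions two and three we read weakly PIC1 as $Ric\geq0$. A compact PIC1 manifold is diffeomorphic to a spherical space form by a theorem of Brendle, see \cite{Brendle}. It is conjectured that a complete noncompact one is diffeomorphic to $\R^n$, see Topping \cite[Section 5]{Topping}. In dimension three this is due to Schoen and Yau \cite{SY}, and Liu \cite{Liu} treated the weak inequality. In higher dimensions, He and Lee \cite{HL} proved the conjecture for manifolds with maximal volume growth, and asked whether growth of order $r^{n-2+\e}$ would be enough. Two neighbouring problems have been settled recently: the PIC1 pinching conjecture \cite{DLSST} and, in the preprint \cite{OpenAI}, Yau's uniformization conjecture.

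In this article we show that, for the universal cover, no growth of volume is needed at all.

\begin{thm}\label{main}
Let $(M,g)$ be a complete noncompact non-collapsed PIC1 manifold of dimension $n$. Then the universal cover of $M$ is diffeomorphic to $\R^n$ if $n\geq5$, and homeomorphic to $\R^4$ if $n=4$.
\end{thm}

Maximal volume growth implies non-collapsing, but the theorem also covers manifolds with linear volume growth. Since a PIC1 manifold is not locally a product, it is a special case of the following soul theorem.

\begin{thm}\label{soul}
The universal cover of a complete non-collapsed weakly PIC1 manifold is isometric to a product $N\times Y$, where $N$ is compact and $Y$ is homeomorphic to a Euclidean space. If $\dim Y\neq4$, then $Y$ is diffeomorphic to a Euclidean space.
\end{thm}

Either factor may be a point. For nonnegative curvature operator this splitting is due to Noronha \cite{Noronha}, and for nonnegative complex sectional curvature to Cabezas-Rivas and Wilking \cite{CW}. They do not need non-collapsing, but they start from the soul of Cheeger and Gromoll \cite{CG}, which is not available here because the sectional curvature may change sign. Theorem \ref{main} falls short of the full conjecture in three respects: we assume non-collapsing, we do not prove that $M$ is simply connected, and we do not identify the smooth structure when $n=4$.

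On a PIC1 manifold the exponential of a Busemann function is strictly $2$-convex \cite{Wu}. If it were proper, Morse theory would finish the proof, as in \cite{Shen}. However, the usual proof of properness needs Toponogov's theorem, and properness can fail under a Ricci bound \cite{PW}. So the gradient flow decreases the volume of cycles, but it may carry them to infinity. The proof consists in understanding what they can converge to.

In section 2 we use Ricci flow to obtain bounded geometry and to show that a limit at infinity either splits or carries a strictly $2$-convex function. In section 3 we show that, if the manifold is not contractible, then the least volume of a nontrivial cycle is attained in an irreducible compact factor of such a limit. In section 4 we foliate the region where these factors are visible. In section 5 we prove a minimum principle for their volume; here the isotropic curvature is used to control the normal holonomy. In section 6 we deduce that the foliated region is the whole manifold, which is absurd. Simple connectivity at infinity is proved in section 7.

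\section{Consequences of the curvature condition}

Let $K$ be the sectional curvature, and let $\mu(x)$ be the minimum of $K(e_1,e_3)+K(e_2,e_3)$ over orthonormal triples at $x$. The cases $\lambda=0,1$ of Definition \ref{pic1} give
\begin{equation}\label{iso}
\mu\geq0,\qquad 2|R_{1234}|\leq K_{13}+K_{14}+K_{23}+K_{24}.
\end{equation}

We prove Theorem \ref{soul} by induction on the dimension. For $n\leq3$ it follows from \cite{CG,SY,Liu}, so let $n\geq4$. By \cite[Theorem 4.1 and Lemma 3.1]{HL}, a complete non-collapsed weakly PIC1 metric is the initial value of a complete weakly PIC1 Ricci flow whose slices at small positive times have bounded curvature and positive injectivity radius. From now on $M$ denotes the universal cover of such a slice, scaled so that $|Rm|\leq10^{-4}$ and $inj\geq100$. Until the final proof in section 7 \emph{we assume that $M$ is noncompact and irreducible}.

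All derivatives of the curvature are bounded. Given points $x_i\in M$, a subsequence of $(M,x_i)$ converges smoothly to a manifold $M_\infty$, which is again an interior slice of a weakly PIC1 Ricci flow. We call its universal cover $X$ the \emph{limit at $x_i$}. In particular $M$ is itself a limit. Limits are real analytic \cite{Kotschwar}. We pass to subsequences without comment, and use the convergence to carry compact objects from $X$ or $M_\infty$ to $M$.

\begin{lma}\label{dichotomy}
If a limit $X$ is irreducible, then $\mu>0$ on $X$. If it is reducible, then $K\geq0$ and $X=N_1\times\dots\times N_s\times Y$, with $N_l$ compact and irreducible and $Y$ contractible.
\end{lma}

\begin{proof}
In the reducible case, take $e_1,e_3$ in one factor and $e_2$ in another to get $K\geq0$, and apply the induction hypothesis to the factors.

Let $X$ be irreducible. If it were Einstein, it would be Ricci flat, being noncompact, and hence flat because $\mu\geq0$. By Berger's theorem the holonomy group is therefore $SO(n)$ or $U(n/2)$. The strong maximum principle of Brendle and Schoen \cite[Theorem 9.13]{Brendle}, whose proof is local, says that the frames with zero isotropic curvature in $X\times\R$ are preserved by parallel transport. So if $K(e_1,e_3)+K(e_2,e_3)=0$, the same holds for the average of $Rm$ over the holonomy group. But the scalar curvature is positive, so this average is a positive multiple of the curvature tensor of $\mathbb S^n$ or $\mathbb{CP}^{n/2}$.
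\end{proof}

For a class $a\in H_k(N;\Z)$, let $|a|$ be the least mass of an integral cycle in $a$.

\begin{lma}\label{compact}
Let $N$ be compact, simply connected, irreducible and weakly PIC1, with $\dim N<n$, and let $0\neq a\in H_k(N;\Z)$, $k\geq2$.
\begin{enumerate}
\item The number $\theta(a)=|a|/\vol(N)^{k/\dim N}$ lies in a set of positive numbers which depends only on $n$ and has no accumulation point in $\R$.
\item There is $c(N)>0$ such that, for every Borel set $E\subset N$, some cycle of least mass in $a$ has mass at least $c(N)\vol E$ in $E$.
\end{enumerate}
\end{lma}

\begin{proof}
By \cite{MM}, \cite{Seshadri} and \cite[Chapter 9]{Brendle}, $N$ is a homotopy sphere, a K\"ahler manifold biholomorphic to some $\mathbb{CP}^l$, or a symmetric space. In the first case $a$ is a multiple of $[N]$ and $\theta$ is an integer. In the second case multiples of linear subspaces have least mass, and $\theta$ is an integer multiple of $(l!)^{j/l}/j!$, where $k=2j$. In the third case there are finitely many spaces up to scaling, each with finitely many classes of bounded mass. For (2), average a least mass cycle over $U(l+1)$ or over the isometry group.
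\end{proof}

We need a smoothing of the distance function which retains more than the usual comparison. We write $\nabla^P$ for the component of the gradient in a subspace $P$.

\begin{lma}\label{distance}
Suppose $K\geq-\eta^2$ on $B(z,R)\subset M$, where $0<\eta\leq1$. On compact subsets of $B(z,R)\setminus\{z\}$, the function $d=d(z,\cdot)$ is a uniform limit of smooth functions $\rho$ with $|\nabla\rho|\leq1$ and the following property. Put $\Xi=(n+1)/\rho-\Delta\rho$. Wherever $\rho\geq2/\eta$,
\begin{gather}
\Hess\rho\leq2\eta g,\qquad \max\{\|\Hess\rho\|,\ 1/\rho,\ 1-|\nabla\rho|^2\}\leq\Xi,\label{d1}\\
\Hess\rho(V,V)\leq(2|V-\nabla\rho|^2+\eta)\,\Xi\quad\text{if }|V|=1,\label{d2}\\
\tr_P\Hess\rho\leq(n+1)/\rho+2\eta|\nabla^P\rho|^2\quad\text{if }\dim P\geq2.\label{d3}
\end{gather}
\end{lma}

\begin{proof}
We ignore errors which can be made arbitrarily small, since the statement leaves room for them. Let $h$ be one of Calabi's upper support functions for $d$, and let $S=\Hess h$. Then $S\nabla h=0$, and $S\leq\frac32\eta$ where $d\geq2/\eta$. Since $\mu\geq0$, the second variation formula bounds the trace of $S$ on any two-plane in $\nabla h^\perp$ by $2/d$. Write the eigenvalues on $\nabla h^\perp$ as $1/d-\alpha_j$ with $\alpha_1\leq\dots\leq\alpha_{n-1}$. Then $\alpha_1+\alpha_2\geq0$, and $n\geq4$ gives $\sum\alpha_j\geq\max|\alpha_j|$. So $\Xi_h=n/d-\tr S$ is at least $\max\{\|S\|,1/d\}$, and
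$$S(V,V)=S(V-\nabla h,V-\nabla h)\leq|V-\nabla h|^2\min\{\Xi_h,2\eta\}.$$
A $j$-plane $P$ has an orthonormal basis $e_1,\dots,e_{j-1},\cos\phi\,e_j+\sin\phi\,\nabla h$, with $e_1,\dots,e_j$ orthonormal in $\nabla h^\perp$. Hence
\begin{equation}\label{tilt}
\tr_PS=\cos^2\phi\sum_{l\leq j}S(e_l,e_l)+\sin^2\phi\sum_{l<j}S(e_l,e_l)\leq\frac jd+2\eta|\nabla^Ph|^2.
\end{equation}

By compactness the support functions are uniformly smooth on balls of a fixed small radius. Add to each the fourth power of the distance from its point of contact. Choose finitely many of them, $h_\alpha$, with sufficiently dense points of contact, and cutoff functions $\phi_\alpha$ equal to one on the half balls. Put $\rho=-L^{-1}\log\sum\phi_\alpha e^{-Lh_\alpha}$. As $L\to\infty$ the derivatives of the cutoffs contribute exponentially small errors. For suitable weights $t_\alpha\geq0$ with sum one we get
$$\nabla\rho=\sum t_\alpha\nabla h_\alpha,\qquad \Hess\rho=\sum t_\alpha S_\alpha-L\sum t_\alpha(dh_\alpha-d\rho)^{\otimes2}.$$
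As $\sum t_\alpha|\nabla h_\alpha-\nabla\rho|^2=1-|\nabla\rho|^2$, we have $\Xi\geq\sum t_\alpha\Xi_{h_\alpha}+L(1-|\nabla\rho|^2)$. This gives \eqref{d1}. Inequality \eqref{d2} follows from $|V-\nabla h_\alpha|^2\leq2|V-\nabla\rho|^2+2|\nabla h_\alpha-\nabla\rho|^2$, and \eqref{d3} from \eqref{tilt}.
\end{proof}

By a \emph{horofunction} we mean a $1$-Lipschitz function $b$ such that every point is the origin of a ray along which $b$ increases with unit speed. Busemann functions are examples. The first part of the next lemma is due to Wu \cite{Wu}. Volumes of images are always counted with multiplicity.

\begin{lma}\label{flow}
Let $b$ be a horofunction on an irreducible limit $X$. There is a smooth $f>0$ with $|\log f-b|\leq1$ and
$$\tr_P\Hess f(x)\geq\tfrac12f(x)\min_{\bar B(x,1)}\mu>0\quad\text{if }\dim P\geq2.$$
The flow $\Phi_\tau$ of $-\nabla f$ exists for all $\tau\geq0$, moves $x$ by at most $\sqrt{\tau f(x)}$, and does not increase volume in any dimension $j\geq2$. For every $j$-dimensional cycle or polyhedron $Z$ and every $x$,
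\begin{equation}\label{gain}
\vol Z-\lim_{\tau\to\infty}\vol\Phi_\tau(Z)\geq c\,\vol(Z\cap B(x,1))\min_{\bar B(x,3)}\mu,
\end{equation}
where $c>0$ is universal.
\end{lma}

\begin{proof}
Distances from far points on the ray from $x$ give lower support functions for $b$. Their Hessians are at least $-1/10$ and, up to an arbitrarily small error, have trace at least $\min_{\bar B(x,1)}\mu$ on two-planes orthogonal to the ray. By the identity in \eqref{tilt}, $e^b$ satisfies the required inequality, without the factor $\frac12$, in the sense of support functions. It can be smoothed as in \cite{Wu}. Along the flow $\int|\nabla f|^2d\tau\leq f(x)$, and the logarithm of the volume element of $P$ has derivative $-\tr_P\Hess f$. For \eqref{gain}, flow for the time $e^{-3}/f(x)$, during which $B(x,1)$ stays in $B(x,2)$.
\end{proof}

In particular, an irreducible limit contains no closed minimal submanifold of dimension at least two.

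\section{Cycles of least volume}

In sections 3 to 6 we suppose that $M$ is not contractible and derive a contradiction. Let $k\geq2$ be least with $H_k(M;\Z)\neq0$. We call a $k$-cycle \emph{essential} if its class in $M$ is nonzero, and we let $W$ be the infimum of the masses of essential cycles. By the deformation theorem \cite{FF}, a cycle of small mass bounds a nearby chain of small mass, and an essential cycle has mass at least some $c_0>0$ in some unit ball. Thus $W>0$. A class in a limit $X$ is called essential if its image in $M$ is essential for all large $i$. Such a class has $|a|\geq W$.

\begin{prop}\label{systole}
For every $\e>0$, some limit has a compact irreducible factor $N$ with an essential class $a\in H_k(N;\Z)$ such that $|a|\leq W+2\e$.
\end{prop}

\begin{proof}
We may assume $\e<c_0/2$. Choose a smooth essential cycle $\Sigma$ of volume less than $W+\e$. If $k=2$, attach discs to its domain to get a piecewise smooth map $u:P\to M$ from a finite simply connected two-complex. If $k\geq3$, we may take $\Sigma$ to be a smooth map $u:P=\mathbb S^k\to M$. This follows from the Hurewicz theorem and from White's theorem \cite{White} that, for $k\geq3$ and a simply connected target, the infima of volume in a homotopy class and in its homology class agree.

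Let $\Phi$ be the flow of Lemma \ref{flow} on $M$ and put $u_i=\Phi_i\circ u$. Then
\begin{equation}\label{minors}
|\Lambda^jdu_i|\leq C\quad\text{for all }j\geq2,
\end{equation}
with $C$ independent of $i$. Choose $x_i$ so that $\Phi_i(\Sigma)$ has volume at least $c_0$ in $B(x_i,1)$. The volumes of $\Phi_i(\Sigma)$ converge, so by \eqref{gain} and Lemma \ref{dichotomy} the limit $X$ at $x_i$ is reducible. Write $X=N_1\times\dots\times N_s\times Y$ as in that lemma, and $M_\infty=X/\Gamma$. We fix a large $R$ and then take $i$ large. The constants $C$ below depend on neither.

A random perturbation will mean the image under a random diffeomorphism, $C^1$-close to the identity, for which the image of each point has bounded density. For a random perturbation of a polyhedron of codimension $j$ and bounded geometry, the coarea formula bounds the expected measure of its preimage by the integral of $C|\Lambda^jdu_i|$.

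\emph{Step 1: lifting to $X$.} Choose $r_0\in[4R,5R]$ so that the preimage under $u_i$ of the shell $\{|d(x_i,\cdot)-r_0|\leq10\}$ has measure at most $C/R$. Take a triangulation of $M$ of bounded geometry and mesh at most one. Over $B(x_i,6R)$ the covering $X\to M_\infty$ is given by a $\Gamma$-valued cocycle on the edges. Give the value $1$ instead to all edges not contained in $B(x_i,r_0)$. The cocycle condition now fails only on triangles in the shell. Let $Q$ be the union of their dual $(n-2)$-cells. We obtain a covering of $M\setminus Q$ which agrees with $X$ over $B(x_i,3R)$.

After a perturbation of $Q$, the set $u_i^{-1}(Q)$ is piecewise smooth of $(k-2)$-measure at most $C/R$. If $k=2$ it is empty, and we put $\Omega=\emptyset$. If $k\geq3$, let $\Omega$ be the geodesic cone over it from a point of $\mathbb S^k$. By averaging we can choose this point so that $\Omega$ has $(k-1)$-measure at most $C/R$. The complement of $\Omega$ is star-shaped about the antipode. In both cases $P\setminus\Omega$ is simply connected, so $u_i$ has a lift $\tilde u$ to $X$ on $u_i^{-1}(B(x_i,3R))\setminus\Omega$.

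Take $t_0<1$ so small that the $3t_0$-neighbourhood of $\Omega$ has volume at most $Ct_0/R$. Let $G$ be the part of the domain of $\Sigma$ on which $d(x_i,u_i)<r$ and $d(\cdot,\Omega)>t$, where $(r,t)$ is chosen at random in $[R,2R]\times[2t_0,3t_0]$. By slicing and \eqref{minors}, the expected mass of the boundary of $\tilde u(G)$ is at most $C/R$. So with probability close to one we can add a small chain to $\tilde u(G)$ and get a cycle $T$ in $X$ of mass at most $W+2\e$. Its image in $M$ differs from $\Phi_i(\Sigma)$ by a cycle of mass at most $W+2\e-c_0<W$. Hence this image is essential.

\emph{Step 2: vanishing of mixed components.} Write $N_1\times\dots\times N_s=N'\times N''$ in any way, and let $\xi'\in H^j(N';\Z/q)$, $\xi''\in H^{k-j}(N'';\Z/q)$ with $0<j<k$. We claim that $\langle\xi'\times\xi'',T\rangle=0$ with probability tending to one as $R\to\infty$. The factors are simply connected, so we may assume $2\leq j\leq k-2$. Take independent random perturbations of cycles dual to $\xi'$ and $\xi''$, and let $Z',Z''$ be their preimages in $X$. With high probability $Z'\cap Z''$ misses the small chain added to $\tilde u(G)$. The pairing then counts the points of $G\cap\tilde u^{-1}(Z'\cap Z'')$.

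Define $G'\supset G$ in the same way as $G$, with parameters in $[2R,3R]\times[t_0,2t_0]$. Consider the $(k-j)$-chain $A=G'\cap\tilde u^{-1}(Z')$ in $\mathbb S^k$. By \eqref{minors}, its expected measure has bounded density, and $\p A$ has expected mass at most $C/R$. Let $E$ and $E'$ be the cones over $A$ and $\p A$ from a uniformly random point, so that $\p E=A-E'$. The expected mass of $E'$ is at most $C/R$. The expected measure of $E$ is dominated by a rotation invariant measure of bounded total mass, so it has bounded density.

The boundary of the one-chain $E\cap G\cap\tilde u^{-1}(Z'')$ consists of the points we are counting, together with points on $E'$ and on $\p G$. By \eqref{minors} and the coarea formula, the expected number of the latter is at most $C/R$. This proves the claim.

A nonzero integral class in $N'\times N''$ pairs nontrivially with a cross product mod $q$ for some $q$, as one sees by splitting the two chain complexes into elementary ones. Only finitely many classes have mass at most $W+2\e$, so finitely many pairings suffice. For large $R$ we can thus choose $T$ with $[T]=a_1+\dots+a_s$, where $a_l$ is the class of its projection to $N_l$. Clearly $|a_l|\leq W+2\e$. This relation holds over any sufficiently large compact totally convex subset of $M_\infty$, since such a set is a deformation retract \cite{CG}. So it holds in $M$, and some $a_l$ is essential for infinitely many $i$.
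\end{proof}

\section{Existence of a foliation}

A \emph{model} is a subset $F\times B$ of a limit $X=F\times Y$, where $B\subset Y$ is a ball of radius $10$ and $F=N_1\times\dots\times N_s$ is a product of compact irreducible factors, each carrying a class $a_l\in H_k(N_l;\Z)$ with $|a_l|=W$. Here $Y$ need not be contractible. By Lemma \ref{compact} and the injectivity radius bound, the numbers $\vol N_l=(W/\theta(a_l))^{\dim N_l/k}$ take finitely many values. So the models form a compact family. Limits of the $N_l$ remain irreducible, by the list in the proof of that lemma.

A \emph{$\delta$-chart} at $x\in M$ is a local diffeomorphism $\varphi:F\times B\to M$ such that $x$ lies on the image of the central slice, $\varphi^*g$ is $\delta$-close to the product metric in $C^{10}$, and every $\varphi_*a_l$ is essential. Letting $\e\to0$ in Proposition \ref{systole} and using the same compactness, we see that $\delta$-charts exist for every $\delta>0$. Let $m\geq2$ be the largest integer such that, for every $\delta>0$, there is a $\delta$-chart with $\dim F=m$. From now on all charts have $\dim F=m$, and $U_\delta$ is the set of points which have a $\delta$-chart.

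We write $\e_\delta$ for any quantity tending to zero with $\delta$. By Lemma \ref{dichotomy} there is $\eta=\e_\delta$ such that
\begin{equation}\label{eta}
K\geq-\eta^2\quad\text{and}\quad\mu\leq\eta^2\quad\text{on }U_\delta.
\end{equation}

\begin{lma}\label{rigid}
The following hold for small $\delta$.
\begin{enumerate}
\item Slices of two $\delta$-charts through a common point, away from $\p B$, are $\e_\delta$-close in $C^5$. In particular $\vol F$ is constant along paths in $U_\delta$.
\item Let $x_i\in U_\delta$ have charts with $\vol F=v_0$, and suppose that the limit $X$ at $x_i$ is reducible. Then $X=F'\times Y'$, the slices of the charts are $\e_\delta$-close to slices $F'\times\{y\}$, and $\vol F'\geq v_0$. If equality holds, then $F'$ belongs to a model, and any points at bounded distance from $x_i$ lie in $U_\delta$ for large $i$.
\end{enumerate}
\end{lma}

\begin{proof}
(1) Otherwise, letting $\delta\to0$, we get local isometries from two models into a limit $X$ with different slices through one point. By analyticity the parallel distributions $TN_l$ extend to $X$, so each $N_l$ is a de Rham factor of $X$. The product of all the factors occurring in either model gives charts with $\dim F>m$, a contradiction.

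(2) Write $X=N_1'\times\dots\times N_r'\times Y$ as in Lemma \ref{dichotomy}, and lift a limit of the charts to $X$. A parallel distribution on $F\times B$ either contains $TN_l$ or is orthogonal to it. By compactness, one of the distributions $TN_j'$, $TY$ almost contains $TN_l$, and the projections of $N_l$ to the other factors have small diameter. Since $a_l$ is essential, this distribution is some $TN_j'$, and $N_l\to N_j'$ is an almost isometric immersion taking $a_l$ to an essential class $a_l'$. Then $|a_l'|\leq2W$, so $N_j'$ has bounded volume by Lemma \ref{compact}.

In the limit $\delta\to0$, $N_l$ becomes a factor of the irreducible limit of $N_j'$. So for small $\delta$ the map $N_l\to N_j'$ is a diffeomorphism, and $\theta(a_l')=\theta(a_l)$ by discreteness. As $|a_l'|\geq W$, we get $\vol N_j'\geq\vol N_l$, with equality only if $|a_l'|=W$. Let $F'$ be the product of these $N_j'$.
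\end{proof}

To choose the slices canonically we borrow the condition of quasi-parallel mean curvature from Lagac\'e and Lynch \cite{LL}. Let $\Sigma$ be $C^{2,\alpha}$-close to a slice of a $\delta$-chart. Its normal Laplacian has exactly $n-m$ small eigenvalues; let $E_\Sigma$ be the sum of their eigenspaces. We call $\Sigma$ a \emph{leaf} if its mean curvature vector $H$ lies in $E_\Sigma$.

For the product metric the slices are leaves, $E_\Sigma$ consists of the constant fields, and the linearized equation is the Laplacian on normal fields of mean zero, which is invertible. By the implicit function theorem, the leaves in a $\delta$-chart form a foliation $\e_\delta$-close in $C^3$ to the product foliation. By Lemma \ref{rigid}(1) and local uniqueness, these fit together to a foliation of a neighbourhood of $U_\delta$. Each leaf is covered by $F$, so it is compact with finite holonomy.

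We let $A(x)$ be the volume of the universal cover of the leaf through $x$, and we always integrate over this cover. In the situation of Lemma \ref{rigid}(2) the leaves converge to slices, and $A(x_i)\to\vol F'$. The factor $F'$ does not change when $x_i$ is moved along paths of bounded length in $U_\delta$.

\section{A minimum principle for the volume}

A \emph{fibre} is the image under a $\delta$-chart of the graph of a map from $F$ to the central unit ball of $B$ with derivative less than $\e_0$. We fix $\e_0$ so small that, for small $\delta$, the volume of a fibre is within a factor $e^{1/10}$ of $\vol F$. Put $p=2n$. A fibre is \emph{regular} if it is $\e_\delta$-close to a slice in $W^{2,p}$.

\begin{lma}\label{replace}
Let $w$ be smooth with $|\nabla w|\leq\delta$, and let $\Sigma$ be a fibre whose chart has its image in $U_\delta$. If $\delta$ is small, there is a regular fibre $\Sigma'$ in this image with $\int_{\Sigma'}e^w\leq\int_\Sigma e^w$.
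\end{lma}

\begin{proof}
Let $\psi\geq0$ be a fixed smooth function on $B$ which vanishes exactly on the central closed ball of radius two. Minimize $\int e^w(1+\sqrt\delta\,\psi)$ among integral cycles homologous to $F$ over the closed ball of radius nine. As $\delta\to0$ the minimizers converge, with their masses, to a slice. Comparison with the central slice gives $\int\psi\leq C\sqrt\delta$, so this slice lies in $\{\psi=0\}$. In the interior the mean curvature is at most $C\sqrt\delta$. By the monotonicity formula and Allard's theorem \cite{Allard}, the minimizer is a small $C^{1,\alpha}$ graph, together with a cycle of small mass near the boundary. The latter bounds, so it is zero by minimality. Elliptic estimates give the $W^{2,p}$ bound. By Lemma \ref{rigid}(1) the graph is a regular fibre in a chart at one of its points.
\end{proof}

Let $\rho$ be as in Lemma \ref{distance}, with $\eta$ as in \eqref{eta}, and let $\Sigma$ be a regular fibre in $\{\rho\geq2/\eta\}$. In its chart we regard $\nabla\rho|_\Sigma$ as a section $\zeta$ of $TF\oplus\R^{n-m}$. By \eqref{d1}, $|\nabla\zeta|\leq C\Xi+\e_\delta$. The only parallel sections are the constants in $\R^{n-m}$. Let $\bar\zeta$ be the $L^2$-projection of $\zeta$ onto them. The Green's function of the connection Laplacian has gradient at most $Cd(x,y)^{1-m}$, and hence
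\begin{equation}\label{poincare}
|\zeta-\bar\zeta|\leq\e_\delta+h\quad\text{for some }h\geq0\text{ with }\int_\Sigma h\leq C\int_\Sigma\Xi.
\end{equation}

\begin{lma}\label{unstable}
Let $w=\lambda\sqrt\rho$ with $\lambda>0$, and suppose $w\leq2$ on $\Sigma$. If $\delta$ is small, then $\Sigma$ is not a stable critical point of $\int e^w$.
\end{lma}

\begin{proof}
Suppose it is. Then $H=\nabla^\perp w$, and for every normal field $V$
\begin{equation}\label{second}
0\leq\int_\Sigma\Big(|\nabla^\perp V|^2-|\langle II,V\rangle|^2-\kappa(V)+\Hess w(V,V)\Big)e^w,
\end{equation}
where $\kappa(V)=\sum_iR(e_i,V,e_i,V)\geq0$. Let $\kappa$ be the trace of this quadratic form. It is at most $\e_\delta$.

The normal bundle has an orthonormal frame $V_1,\dots,V_{n-m}$ which is $W^{1,p}$-close to a constant frame. By the implicit function theorem we may assume that its connection form $\alpha$ is coclosed on $F$. By \eqref{iso} and the Ricci equation,
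$$|d\alpha|\leq C(\kappa+|II|^2+|\alpha|^2).$$
Since $H^1(F;\R)=0$, we have $\|\alpha\|_2\leq C\|d\alpha\|_q$ with $1/q=1/2+1/p$. The $L^p$ norms of $II$ and $\alpha$ are at most $\e_\delta$, so H\"older's inequality gives
\begin{equation}\label{holonomy}
\int_\Sigma|\alpha|^2\leq\e_\delta\int_\Sigma(\kappa+|II|^2).
\end{equation}

Let $V$ be a unit linear combination of the $V_a$ with constant coefficients, and put $\beta=1/(4n+8)$. Add \eqref{second} for $V$ to $\beta$ times the sum of \eqref{second} for the $V_a$. By \eqref{holonomy} the gradient terms are absorbed. The divergence theorem gives $\int_\Sigma(\tr_{T\Sigma}\Hess w+|\nabla w|^2)e^w=0$. Hence
$$0\leq\int_\Sigma\big(\Hess w(V,V)+\beta\Delta w+\beta|\nabla w|^2\big)e^w.$$
Put $w'=w/(2\rho)\leq1/\rho$. Then $\Hess w=w'(\Hess\rho-d\rho^2/(2\rho))$, so
\begin{equation}\label{key}
0\leq\int_\Sigma\Big(\Hess\rho(V,V)-\frac{\langle V,\nabla\rho\rangle^2}{2\rho}+\frac1{4\rho}-\beta\,\Xi\Big)w'e^w.
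\end{equation}

Fix $\gamma=\sqrt{\beta/8}$. By \eqref{poincare} and \eqref{d1}, outside a set of measure at most $C\int_\Sigma\Xi$ we have $|\zeta-\bar\zeta|\leq\gamma/4$ and $|\nabla\rho|\geq1-\gamma/4$. So we can choose $V$ such that $|V-\nabla\rho|\leq\gamma$ outside that set. There the bracket in \eqref{key} is at most $-\beta\Xi/2$, by \eqref{d2}. On the exceptional set it is at most $3\eta-\beta\Xi$. The weight $w'e^w$ varies by a bounded factor on $\Sigma$. Thus $\int_\Sigma\Xi\leq C\eta\int_\Sigma\Xi$ with $C$ independent of $\delta$. This is impossible for small $\delta$, because $\Xi>0$.
\end{proof}

\begin{prop}\label{minimum}
Let $\delta$ be small and $0<\tau\leq1$. Suppose $R_i\to\infty$, $B(z_i,2R_i)\subset U_\delta$, $d(y_i,z_i)\leq R_i/4$, and that every fibre meeting $B(z_i,R_i)$ has volume at least $e^{-\tau/4}A(y_i)$. Then the limit at $z_i$ is reducible, and $\lim A(z_i)\leq e^\tau\lim A(y_i)$.
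\end{prop}

\begin{proof}
Let $\rho$ approximate the distance from $z_i$. Put $w=\tau\sqrt{\rho/R_i}$ where $\rho\geq1$, and extend it smoothly over the pole so that $\sup|\nabla w|\to0$. Minimize $\int e^w$ among fibres meeting $B(z_i,R_i)$. The leaf through $y_i$ gives the value at most $e^{\tau/2+o(1)}A(y_i)$. A fibre at bounded distance from the boundary of the ball gives at least $e^{3\tau/4-o(1)}A(y_i)$. So a minimizing sequence stays far from the boundary, and by Lemma \ref{replace} it can be chosen to consist of regular fibres. Its $C^1$ limit $\Sigma_i$ is a regular fibre and a smooth stable critical point.

By Lemma \ref{unstable}, $\Sigma_i$ meets $\{\rho\leq2/\eta\}$. Its mean curvature tends to zero. So the limit at $z_i$ contains a closed minimal submanifold of volume at most $e^\tau\lim A(y_i)$, and is therefore reducible. This submanifold projects onto the factor $F'$ of Lemma \ref{rigid}(2), which gives the inequality.
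\end{proof}

\section{Contractibility}

We will use the following form of the waist inequality of Almgren and Gromov. The proof is Gromov's filling argument \cite{Gromov}.

\begin{lma}\label{waist}
Let an open $n$-manifold be foliated by compact $m$-dimensional leaves with finite holonomy, $0<m<n$. Let $h$ be a Lipschitz map from it to $\mathbb S^n$ which is constant outside a compact set and has odd degree. Then the holonomy cover of some leaf has image of volume at least $c(n)>0$.
\end{lma}

\begin{proof}
By Reeb stability the leaf space is an orbifold. Triangulate it finely, with the singular strata as subcomplexes. Lifting a simplex $\sigma$ to an orbifold chart gives a map from $\sigma\times L$ to the manifold, where $L$ is a holonomy cover. Composing with $h$ gives a chain $c(\sigma)$ mod $2$, with $\p c(\sigma)=c(\p\sigma)$. It vanishes if the isotropy group of $\sigma$ has even order.

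If the conclusion fails, all $c(\sigma)$ have small mass. The isoperimetric inequality then gives, by induction on $\dim\sigma<n-m$, small chains $c'(\sigma)$ with $\p c'(\sigma)=c(\sigma)+c'(\p\sigma)$. We take $c'(\sigma)=0$ whenever the right side is zero. For a top simplex, $c(\sigma)+c'(\p\sigma)$ is an $n$-cycle of small mass, hence zero. Now sum over the top simplices. A face of codimension one either occurs twice or lies in a mirror, where $c'=0$. Hence $\sum c(\sigma)=0$, and the degree is even.
\end{proof}

\begin{thm}\label{contractible}
$M$ is contractible.
\end{thm}

\begin{proof}
We continue the argument by contradiction, with a fixed small $\delta$. Since $\mu>0$ on $M$, \eqref{eta} lets us assume $U_\delta\neq M$. Choose $x_i\in U_{1/i}$ and put $D_i=d(x_i,M\setminus U_\delta)$. The limit at $x_i$ contains a model, so $D_i\to\infty$ by Lemma \ref{rigid}(2). On $B(x_i,D_i)$ the number $\vol F$ is constant, and we may assume that it equals $v_0$ for all $i$.

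\begin{claim}\label{c1}
If $D_i-d(x_i,y_i)\to\infty$, then the limit at $y_i$ is reducible. For every $s>0$, $A\to v_0$ uniformly on $B(x_i,(1-s)D_i)$.
\end{claim}

\begin{proof}[Proof of claim]
The first assertion is Proposition \ref{minimum} with $z_i=y_i$ and $\tau=1$. By Lemma \ref{rigid}(2), fibres through such points then have volume at least $v_0-o(1)$, since they project onto $F'$. Any point of $B(x_i,(1-s)D_i)$ is joined to $x_i$ by a bounded number of steps of length at most $sD_i/8$ within that ball. We have $A(x_i)\to v_0$. At each step apply Proposition \ref{minimum} with $R_i=sD_i/2$ and arbitrarily small $\tau$.
\end{proof}

\begin{claim}\label{c2}
There is $C_0$ such that $\inf_{B(y_i,1)}A\leq v_0+o(1)$ whenever $d(x_i,y_i)\leq D_i-C_0$.
\end{claim}

\begin{proof}[Proof of claim]
Fix a small $s>0$. By Claim \ref{c1} we may assume $d(x_i,y_i)\geq(1-s)D_i$. Let $\rho$ approximate the distance from $x_i$. We work in the union $\mathcal D$ of the leaves contained in $\{D_i/2<d(x_i,\cdot)<D_i-1\}$, and denote means over leaves by a bar. On a leaf $\Sigma$ put $Z=e^{2\eta(\bar\rho-\rho)}\nabla\rho$.

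The normal fields which arise by varying $\Sigma$ through leaves are almost constant, so they project isomorphically onto $E_\Sigma$. Let $\mathcal V$ be the one with the same projection as $Z^\perp$. This defines a vector field on $\mathcal D$, with $|\mathcal V|\leq2$, whose flow maps leaves to leaves. Since $H\in E_\Sigma$, \eqref{d3} gives
\begin{equation}\label{exact}
\mathcal VA=-\int_\Sigma\langle H,\mathcal V\rangle=-\int_\Sigma\langle H,Z\rangle=\int_\Sigma\dv_\Sigma Z\leq\frac C{D_i}A.
\end{equation}
It is important that \eqref{exact} contains no error term $\e_\delta$.

In a chart, $\mathcal V$ equals the mean of the $B$-component of $\nabla\rho$, up to an error $\e_\delta$ in $C^0$ and $\e_\delta(1+\bar\Xi)$ in $C^1$. Moreover $\int_\Sigma\tr_{T\Sigma}\Hess\rho=-\int_\Sigma\langle H,\nabla\rho\rangle$ has size $\e_\delta$. So $\dv\mathcal V$ is the mean of $\Delta\rho$, up to $\e_\delta(1+\bar\Xi)$. Using also \eqref{poincare} and \eqref{d1}, we get for large $i$
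$$\dv\mathcal V\leq-\tfrac12\bar\Xi+\e_\delta,\qquad \mathcal V\bar\rho\geq|\bar\zeta|^2-\e_\delta\geq1-C\bar\Xi-\e_\delta.$$
Let $J(\tau)$ be the Jacobian of the flow of $-\mathcal V$. As long as a trajectory stays in $\mathcal D$, it follows that
\begin{equation}\label{descent}
\bar\rho(\tau)\leq\bar\rho(0)-\tau/2+C\log J(\tau).
\end{equation}

The integral of $J(\tau)$ over those points of $B(y_i,1)$ whose trajectories exist up to time $\tau$ is at most $\vol B(y_i,1+2\tau)\leq C(1+\tau)^n$. By Chebyshev's inequality, some point of $B(y_i,1)$ satisfies $J(\tau)\leq C(1+\tau)^{n+2}$ at every integer time at which its trajectory exists. By \eqref{descent}, this trajectory has $\bar\rho(\tau)\leq\bar\rho(0)-\tau/4+C$. If $C_0$ is large, it therefore stays in $\mathcal D$ until it enters $B(x_i,(1-s)D_i)$, which happens by the time $5sD_i$. By \eqref{exact} and Claim \ref{c1}, its starting point has $A\leq e^{Cs}v_0+o(1)$. Now let $s\to0$.
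\end{proof}

Choose $z_i\notin U_\delta$ with $d(x_i,z_i)\leq D_i+1/i$, and let $X$ be the limit at $z_i$. The functions $D_i-d(x_i,\cdot)$ converge to a horofunction $b$ on $X$, and the foliations converge on $\{b>1\}$. By the two claims, Lemma \ref{rigid}(2) and a diagonal argument,
\begin{equation}\label{high}
\text{leaves on which $b\to\infty$ subconverge to the factor $F$ of a model,}
\end{equation}
with $\vol F=v_0$ and with the classes $a_l$ essential. We obtain a contradiction in each of three cases.

\emph{Case 1: $X$ is reducible.} Along a ray in $\{b>1\}$ on which $b\to\infty$, the leaves are slices of one factor $F'$. By \eqref{high}, $\vol F'=v_0$. So $z_i\in U_\delta$ by Lemma \ref{rigid}(2), contrary to the choice of $z_i$.

\emph{Case 2: $X$ is irreducible and $m=2$.} Then $k=2$, the leaves are essential spheres, and $v_0\leq W$. By Claim \ref{c2} there are leaves of area at most $W+o(1)$ at bounded distance from $z_i$. Since $\mu>0$ on $X$, this contradicts \eqref{gain}.

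\emph{Case 3: $X$ is irreducible and $m\geq3$.} Let $f$ and $\Phi$ be given by Lemma \ref{flow} for $b$. Fix a small ball $B_0\subset\{b>10\}$ on whose closure $\nabla f\neq0$. For large $t$ and $T$, choose a Lipschitz function $\tau:X\to[0,T]$ which is constant on leaves, equal to $T$ on $\{b\leq t\}$ and zero on $\{b\geq t+C\}$. The map $\Psi(x)=\Phi_{\tau(x)}(x)$ is homotopic to the identity through maps of uniformly bounded displacement, so it is proper of degree one. Also $\Psi^{-1}(B_0)\subset\{b>8\}$. Compose $\Psi$ with a map to $\mathbb S^n$ which collapses the complement of $B_0$. Lemma \ref{waist} gives a leaf $L$ with
\begin{equation}\label{big}
\vol(\Psi(L)\cap B_0)\geq c_1,
\end{equation}
where $c_1>0$ is independent of $t$ and $T$.

We claim that $\tau<T$ on $L$ if $T$ is large compared with $t$. Otherwise consider $x\in L$ with $\Phi_T(x)\in B_0$. At some time its trajectory has speed at most $\sqrt{f(x)/T}$. The differential of the flow from that time to $T$ maps $\nabla f$ to $\nabla f$, so its largest singular value satisfies $\sigma_1\geq c\sqrt{T/f(x)}$. Areas do not increase, so the other singular values are at most $1/\sigma_1$. Hence the $m$-dimensional Jacobian of $\Phi_T$ at $x$ is at most $\sigma_1^{2-m}$. As $f\leq e^{t+C}$ on $L$ and the volume of $L$ is bounded, this contradicts \eqref{big} for large $T$.

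So for every large $t$ there is a leaf $L_t\subset\{b>t\}$ which satisfies \eqref{big}, and on it $\Psi$ is a single map $\Phi_\tau$. On a subset $E_t\subset L_t$ of volume at least $c$, this map takes values in $B_0$ and has Jacobian at least $c$. Since it does not increase areas and $m\geq3$, all its singular values along $L_t$ are bounded above and below on $E_t$.

By \eqref{high} and Lemma \ref{compact}(2), applied on a suitable slice $N_1\times\{pt\}$ of $F$, the leaf $L_t$ carries an essential cycle of volume $W+o(1)$ with volume at least $c$ in $E_t$, as $t\to\infty$ along a subsequence. Its image under $\Phi_\tau$ has volume at most $W+o(1)$, and volume at least $c'>0$ in $B_0$. Carry this cycle to $M$. Since $\mu>0$ on $X$, \eqref{gain} produces an essential cycle of volume less than $W$. This is the final contradiction.
\end{proof}

\section{Topology at infinity and the proof of Theorem \ref{soul}}

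We now know that $M$ is contractible. It has one end, by the splitting theorem. Call a compact set $Z\subset M$ \emph{knotted} if outside every compact set there is a loop which is not contractible in $M\setminus Z$. This property is invariant under isotopy.

\begin{lma}\label{link}
If $M$ contains a knotted piecewise smooth $(n-2)$-dimensional polyhedron $Z$, then it contains a knotted closed $(n-2)$-dimensional submanifold $Z'$ with $\vol Z'\geq c(n)$. If $Z$ is itself a closed submanifold, we can arrange $\vol Z'\leq\frac34\vol Z$.
\end{lma}

\begin{proof}
Let $\Phi$ be the flow of Lemma \ref{flow} for a Busemann function $b$ on $M$, and put $Z_i=\Phi_i(Z)$. Fix a small $\e>0$. We can choose points $x_i^1,\dots,x_i^s$, with mutual distances tending to infinity, such that $Z_i$ has volume at least $\e$ in each $B(x_i^j,1)$, and at most $\e$ in every unit ball far from all $x_i^j$. Let $(M^j,x^j)$ be the limit of $(M,x_i^j)$, and let $\nu^j$ be the limit on it of the volume measures of $Z_i$. By \eqref{gain} and Lemma \ref{dichotomy}, $M^j$ has $K\geq0$. So it is diffeomorphic to the normal bundle of a soul $S^j$ \cite{CG}.

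The soul does not have codimension one. Otherwise its copy in $M$ would be two-sided and would bound a compact region, and $M^j=S^j\times\R$. Take a parallel copy far out on the unbounded side. On it $b$ exceeds its values on $B(x_i^j,1)$ by more than two. So trajectories starting in that ball stay in a compact set, on which $f$ is uniformly $2$-convex. The flow would then reduce the volume of $Z_i$ by at least $\e$, which is impossible for large $i$.

Suppose $S^j$ has codimension two. The mixed curvatures vanish along a soul \cite{CG}, so its normal bundle is flat by \eqref{iso}. Then $M^j$ is locally a product \cite{Walschap}: it is fibred over $S^j$ by totally geodesic planes $Y_q$, $q\in S^j$. Call $j$ \emph{light} if $Z$ is a closed submanifold and $\nu^j(M^j)<\frac32\vol S^j$, and \emph{heavy} otherwise. Let $Z'$ be the union of the copies in $M$ of the heavy souls, for a large $i$. It suffices to show that $Z'$ is knotted. Indeed it is then nonempty, and both volume bounds follow.

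Take $R$ so large that each $\nu^j$ has very small mass outside $B(x^j,R-50)$, and so that $Z_i$ has volume at most $\e$ in all unit balls outside the balls $B(x_i^j,R-50)$. Let $T^j$ be a compact tubular neighbourhood of $S^j$ containing $B(x^j,R+100)$. In codimension two we take its discs in the planes $Y_q$. Let $\hat T^j$ be the $20$-neighbourhood of $T^j$.

Let $j$ be light, and choose $q\in S^j$ uniformly at random. As $M$ is contractible, $Z$ bounds mod $2$, so $Z_i$ bounds a chain of bounded volume. Slice this chain at a large distance from $x^j$ where the slice has small volume. We find that $Y_q$ meets $Z_i\cap\hat T^j$ in an even number of points, with probability close to one. The expected number of points is less than $3/2$. Hence
\begin{equation}\label{prob}
\mathbb P\big(Y_q\cap Z_i\cap\hat T^j\neq\emptyset\big)<0.77.
\end{equation}

We next construct a two-complex which misses $Z_i$. Take a $1$-net in the complement of the balls $B(x_i^j,R)$, and move each point independently at random by at most $1/10$. For each light $j$, add a $1$-net of $Y_q\cap T^j$, perturbed in the same way within $Y_q$. Consider all geodesic triangles with these vertices and with sides at most $10$. A triangle on vertices of the first net meets $Z_i$ with probability at most $C$ times the volume of $Z_i$ near it, which is at most $C\e$. Each such event depends on a bounded number of the others.

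For light $j$, let $\mathcal A_j$ be the event that some triangle with a vertex in the net of $Y_q$ meets $Z_i$. Such a triangle lies either in $Y_q$ or outside $B(x^j,R-20)$. By \eqref{prob} and the choice of $R$, $\mathbb P(\mathcal A_j)\leq0.8$, and the other events on which $\mathcal A_j$ depends have small total probability. Apply the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, giving $\mathcal A_j$ the weight $0.9$ and each other event $20$ times its probability. It shows that with positive probability no triangle meets $Z_i$.

Suppose that $Z'$ is not knotted. Then every sufficiently distant loop bounds a disc missing the heavy souls. By general position, the disc misses the souls of codimension at least three and meets the light ones transversally. So we can move it off $T^j$ when $j$ is not light, and arrange that inside each light $T^j$ it lies in $Y_q$. Subdivide the disc finely and send each vertex to a nearby net point, using the net of $Y_q$ in the light $T^j$. This gives a contraction of the loop in $M\setminus Z_i$. But $Z_i$ is knotted, a contradiction.
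\end{proof}

\begin{thm}\label{infinity}
$M$ is simply connected at infinity.
\end{thm}

\begin{proof}
Iterating Lemma \ref{link} shows that no $(n-2)$-dimensional polyhedron is knotted. Let $D$ be a compact smooth domain, and let $Z$ be the $(n-2)$-skeleton of a triangulation of $\p D$. Every sufficiently distant loop bounds a disc which misses $Z$ and is transverse to $\p D$. The disc meets $\p D$ in circles, each contained in an open $(n-1)$-simplex. Fill the outermost circles inside those simplices and push the result off $D$. This contracts the loop in $M\setminus D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{soul}]
Lift the Ricci flow $g(t)$ of section 2 to the universal cover, and fix a small $t>0$. If the cover is compact there is nothing to prove. If $g(t)$ is reducible, apply the induction hypothesis to its factors. Otherwise the cover is contractible and simply connected at infinity, by Theorems \ref{contractible} and \ref{infinity}. It is then homeomorphic to $\R^n$, by Stallings \cite{Stallings} for $n\geq5$ and Freedman \cite{Freedman} for $n=4$.

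In all cases $g(t)$ splits as $N\times Y$, with $N$ compact and $Y$ homeomorphic to a Euclidean space. This splitting is unique, since $N$ is the product of the compact de Rham factors. It persists to later times by the uniqueness of Ricci flows with bounded curvature \cite{CZ}. So it is independent of $t$, and it holds for $g(0)$ by continuity. Finally, Euclidean spaces of dimension other than four have a unique smooth structure.
\end{proof}

\end{document}
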